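\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\T}{\mathbf T}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fg}{\mathfrak g}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
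\newcommand{\sC}{\mathsf C}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\dd}[1]{\langle\!\langle#1\rangle\!\rangle}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}

\title{Scaling-critical stochastic PDEs at weak coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the weak coupling limit of semilinear stochastic heat equations with polynomial nonlinearity in their critical dimension. The class contains the two-dimensional KPZ equation with an arbitrary quadratic form, the dynamical $\Phi^4_4$ model, and the four-dimensional stochastic Yang--Mills equation. If the noise is mollified at scale $\eps$ and has variance $\hat g/|\log\eps|$ with $\hat g$ small, then one linear counterterm suffices, and the solutions obey a law of large numbers and a central limit theorem. The limiting coefficients are given by the one-loop renormalisation group flow at time $\hat g$. For KPZ this is the flow predicted by Wolf. For Yang--Mills, the gauge structure is restored in the limit and the coupling is renormalised with the coefficient $11/3$ of asymptotic freedom. Neither a Cole--Hopf transform nor an invariant measure is used.
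\end{abstract}

\tableofcontents

\section{Introduction}

This article is concerned with the equations
\begin{equation}\label{E}\tag{E}
\partial_t\phi=\Delta\phi+\cD\big(\cF(\phi)+M_\eps\phi+f+\sqrt g\,\xi_\eps\big)\;,\qquad \phi(0,\cdot)=0\;,\qquad g=\frac{\hat g}{|\log\eps|}\;,
\end{equation}
posed on the torus $\T$ of side $\Lambda\ge1$ in dimension $d\in\{2,4\}$. The unknown takes values in a Euclidean space $E$, and the expression in brackets in a Euclidean space $E'$. If $d=4$, then $E'=E$ and $\cD$ is the identity. If $d=2$, then $\cD=\cD_1\partial_1+\cD_2\partial_2$ for two linear maps $\cD_i:E'\to E$. The noise is $\xi_\eps=\varrho_\eps*\xi$, where $\xi$ is an $E'$-valued space-time white noise. The mollifier $\varrho$ is smooth, supported in the unit ball, even in $x$ and of integral one, and it is rescaled parabolically. The matrix $M_\eps$ is a counterterm, and $f$ is a smooth deterministic forcing supported in $\{t>0\}$.

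To describe the nonlinearity, give dimension $1$ to $\phi$ and to $\partial_i$, and dimension $2$ to $\partial_t$. White noise then has dimension
\[
\omega=\tfrac d2+1\;.
\]
Let $\fM$ be the finite-dimensional space of $E'$-valued differential polynomials in $\phi$ of dimension exactly $\omega$. We let $\cF$ be \emph{any} element of $\fM$ without linear part. Thus $\cF$ is a quadratic form in $\phi$ if $d=2$, and a combination of terms $\phi\,\partial_i\phi$ and $\phi^3$ if $d=4$. Leaving out $M_\eps$ and $f$, the main examples are
\begin{align}
\partial_th&=\Delta h+\langle\nabla h,Q\nabla h\rangle+\sqrt g\,\xi_\eps\;,&&d=2\;,\tag{KPZ}\label{KPZ}\\
\partial_t\phi&=\Delta\phi-\phi^3+\sqrt g\,\xi_\eps\;,&&d=4\;,\tag{$\Phi^4$}\label{Phi}\\
\partial_tA&=-\mathrm d_A^*F_A-\mathrm d_A\mathrm d^*A+\sqrt g\,\xi_\eps\;,&&d=4\;.\tag{YM}\label{YM}
\end{align}
In \eqref{KPZ}, $Q$ is a symmetric matrix and $\phi=\nabla h$. In \eqref{YM}, $A$ is a one-form with values in a compact simple Lie algebra $\fg$, and $F_A$ is its curvature. Dividing the unknown by $\sqrt g$ moves the small parameter in front of the nonlinearity, which is why this regime is called weak coupling.

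In lower dimensions these equations are subcritical. They are then covered by regularity structures \cite{Hai14,BCCH,CCHS}, and many of them also by paracontrolled calculus \cite{GIP} and by renormalisation group methods \cite{Kup,Duch}. Our point of departure is the work of Hairer and Labb\'e \cite{HL}, who construct the multiplicative stochastic heat equation on the line and the parabolic Anderson model on $\R^3$. They point out two restrictions: subcriticality bounds the dimension, and the KPZ equation is reached only through the Cole--Hopf transform. The second restriction has since been removed in dimension one \cite{PR,ZZZ}. The first is shared by all the general theories.

In the critical dimension, results have been obtained equation by equation. For \eqref{KPZ} with $Q=\mathrm{Id}$ and noise white in time, the Cole--Hopf transform and It\^o calculus give tightness \cite{CD} and Gaussian fluctuations \cite{CSZ,Gu}. It\^o calculus also applies to nonlinear multiplicative noise \cite{DG}. For $Q=\mathrm{diag}(1,-1)$ and for the stochastic Burgers equation, a suitable regularisation has a Gaussian invariant measure, and the stationary solution can be studied through its generator \cite{CET,CGT}. Without such structure, the one singular equation treated so far is, to our knowledge, the linear Anderson model in dimension four. Gabriel and Rosati \cite{GR} analysed its perturbative series term by term. Deng and Shen \cite{DS} then proved convergence for small $\hat g$ by expanding to order $|\log\eps|$, and named $\Phi^4_4$ and Yang--Mills as the next targets. The renormalisation group has been applied to the corresponding \emph{static} models \cite{GK,Bal}, but this gives no control on the dynamics.

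Let us explain where the difficulty lies. Each of the $|\log\eps|$ scales between $\eps$ and $1$ changes the coefficients of the equation by an amount of order $g$, so all orders of perturbation theory contribute to the limit. One cannot afford to lose a constant factor per scale, nor a logarithm of $g$ in the size of these changes. The variance of the noise is itself one of the running coefficients, so the noise felt at large scales is not the one that was put in. Finally, the equation may blow up if the rescaled noise is large in a single one of $\eps^{-d-2}$ space-time boxes. We therefore need Gaussian tail bounds on the effective noise, with constants that are uniform in the scale.

We do not expand the solution. First, following Kupiainen \cite{Kup}, we write an exact closed equation for the solution filtered at scale $\eps L^n$. Its right hand side, the \emph{effective force}, is a random analytic functional. Second, we bound the fluctuations of this functional. We do so by looking back a number $m\approx|\log g|^3$ of steps, instead of one. Whatever is older than $m$ steps has been averaged so often that it is described by its variance alone, and whatever is more recent is a small correction. This prevents the constants from accumulating. Third, the same device shows that the coefficients and the variance follow an ordinary differential equation
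\begin{equation}\label{flow}
\dot\cF_s=\beta(\cF_s,\Sigma_s)\;,\qquad\dot\Sigma_s=\gamma(\cF_s,\Sigma_s)\;,\qquad(\cF_0,\Sigma_0)=(\cF,\mathrm{Id})\;.
\end{equation}
Here $\cF_s\in\fM$, $\Sigma_s$ is a covariance matrix on $E'$, and $\beta,\gamma$ are the one-loop integrals defined in \eqref{betagamma}. We write $(\cF_*,\Sigma_*)$ for the value of \eqref{flow} at $s=\hat g$, and $\cF_*^{(1)}$ for the linear part of $\cF_*$. Our main result is the following.

\begin{theorem}\label{main}
There exists $g_0>0$, depending on $\cD$, $\cF$ and $\varrho$, with the following property. Let $0<\hat g<g_0$, and let $\Lambda$ either be fixed or tend to infinity with $\log\Lambda=o(|\log\eps|)$. Then there are deterministic matrices $M_\eps=O(g\eps^{-2})$, equal to zero if $d=2$, such that for every $T>0$ the solution $\phi_\eps$ of \eqref{E} behaves as follows when $\eps\to0$.
\begin{enumerate}
\item[(i)] Let $f=0$. With probability tending to one, $\phi_\eps$ exists on $[0,T]$. Moreover $g^{-1/2}\phi_\eps$ converges in law, as a space-time distribution, to the solution of
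\begin{equation}\label{lin}
\partial_t\Psi=\Delta\Psi+\cD\big(\cF_*^{(1)}\Psi+\Sigma_*^{1/2}\xi\big)\;,\qquad\Psi(0,\cdot)=0\;,
\end{equation}
posed on $\T$ if $\Lambda$ is fixed and on $\R^d$ otherwise.
\item[(ii)] Let $\Lambda$ be fixed, and suppose that
\begin{equation}\label{nonlin}
\partial_t\Phi=\Delta\Phi+\cD\big(\cF_*(\Phi)+f\big)\;,\qquad\Phi(0,\cdot)=0\;,
\end{equation}
has a smooth solution on $[0,T]$. With probability tending to one, $\phi_\eps$ exists on $[0,T]$, and $\phi_\eps\to\Phi$ in probability as a space-time distribution.
\end{enumerate}
\end{theorem}

The flow \eqref{flow} does not involve $\varrho$, so neither do the limits. Computing it in the three examples gives the next statements, in which $\hat g<g_0$.

\begin{corollary}\label{corKPZ}
For \eqref{KPZ} with any $Q$, the field $g^{-1/2}\nabla h_\eps$ converges in law to $\nabla u$, where $\partial_tu=\nabla\cdot\nu\nabla u+\sqrt\Sigma\,\xi$. The pair $(\nu,\Sigma)$ is the value at time $\hat g$ of the solution, started from $(\mathrm{Id},1)$, of
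\begin{equation}\label{wolf}
\dot\nu=\Sigma\,\frac{2Q\nu^{-1}Q-\tr(\nu^{-1}Q)\,Q}{16\pi\sqrt{\det\nu}}\;,\qquad
\dot\Sigma=\Sigma^2\,\frac{(\tr\nu^{-1}Q)^2+2\tr\big((\nu^{-1}Q)^2\big)}{32\pi\sqrt{\det\nu}}\;.
\end{equation}
\end{corollary}

\begin{corollary}\label{corPhi}
For \eqref{Phi} one has $\Sigma_*=1$ and $\cF_*(\phi)=-\big(1+\frac{9\hat g}{16\pi^2}\big)^{-1}\phi^3$.
\end{corollary}

For \eqref{YM}, fix an invariant scalar product on $\fg$ with orthonormal basis $(e_a)$, and define $c_\fg>0$ by $\sum_a\ad_{e_a}^2=-c_\fg$.

\begin{corollary}\label{corYM}
For \eqref{YM} there are positive constants $Z,\kappa,\alpha,a$, depending on $\hat g$, such that in case (ii) the field $ZA_\eps$ converges to the solution of the Yang--Mills heat flow
\[
\partial_tA=-\kappa\,\mathrm d_A^*F_A-\alpha\,\mathrm d_A\mathrm d^*A+af\;,
\]
while in case (i) the field $Zg^{-1/2}A_\eps$ converges in law to the solution of
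\[
\partial_tB=-\kappa\,\mathrm d^*\mathrm dB-\alpha\,\mathrm d\mathrm d^*B+\sqrt\kappa\,\Big(1-\frac{11c_\fg}{48\pi^2}\,\hat g\Big)^{-1/2}\xi\;.
\]
\end{corollary}

\begin{remark}
Equation \eqref{YM} is formally the Langevin dynamics of the Yang--Mills measure with squared coupling constant $e_0^2=g/2$. The first limit in Corollary~\ref{corYM} fixes the normalisation $Z$ of the connection. The second then says that the coupling $e$ observed at unit scale satisfies
\[
\frac1{e^2}=\frac1{e_0^2}-\frac{11}3\,\frac{c_\fg}{8\pi^2}\,\log\frac1\eps\;,
\]
which is the law of Gross, Wilczek and Politzer \cite{GW,Pol}. It was recovered perturbatively from the Langevin equation in \cite{BHS,Oka}. Mollification breaks gauge covariance, yet no counterterm other than $M_\eps$ is needed to obtain a limit of Yang--Mills form.
\end{remark}

\begin{remark}
The system \eqref{wolf} is the flow predicted by Wolf \cite{Wolf}. If $\det Q\ne0$, it drives the ratio of the eigenvalues of $\nu^{-1}Q$ towards the sign of $\det Q$. For $Q=\mathrm{Id}$, the function $e^{h_\eps}$ solves the mollified multiplicative heat equation of \cite{HL} in the critical dimension, and we find $\nu=\mathrm{Id}$ and $\Sigma=(1-\hat g/4\pi)^{-1}$. For $Q=\mathrm{diag}(1,-1)$ we find $\nu=\Sigma\,\mathrm{Id}$ and $\Sigma=(1+\hat g/4\pi)^{1/2}$. Up to normalisation, these are the constants of \cite{CSZ} and \cite{CET}.
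\end{remark}

\begin{remark}
Theorem~\ref{main} has definite limitations. As in \cite{DS}, the constant $\hat g$ must be small, whereas \cite{CSZ,CET} cover the whole lifetime of the flow in their two special cases. The initial condition is zero. The limiting fluctuations are Gaussian, so no interacting field theory is being constructed.
\end{remark}

Section~\ref{sec:flow} defines the flow \eqref{flow} and derives the three corollaries from Theorem~\ref{main}. Section~\ref{sec:forces} introduces effective forces and the renormalisation map. Their fluctuations are bounded in Section~\ref{sec:stoch}, and their coefficients are shown to follow \eqref{flow} in Section~\ref{sec:coupl}. Theorem~\ref{main} is proved in Section~\ref{sec:final}.

\subsection{Notations}
For $z=(t,x)$ and $r>0$ we set $|z|=|t|^{1/2}+|x|$ and $rz=(r^2t,rx)$, so that space-time has homogeneous dimension $2\omega$. Kernels are rescaled by $\varrho_r(z)=r^{-2\omega}\varrho(z/r)$, and $t$ counts twice in the degree of a polynomial. Functions on $\T$ are viewed as periodic functions, and solutions are extended by zero to negative times. We write $G$ for the heat kernel and $K=\cD G$. The change of units
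\begin{equation}\label{units}
\phi\mapsto\ell\,\phi(\ell\,\cdot)\;,\qquad v\mapsto\ell^\omega v(\ell\,\cdot)
\end{equation}
preserves the relation $\phi=K*v$, the relations $v=\cF(\phi)$ with $\cF\in\fM$, and the law of a white noise $v$.

For a random variable we write $X^\circ=X-\E X$, $\|X\|_p$ for its $L^p$ norm, and $\|X\|_{\psi_a}=\sup_{p\ge1}p^{-1/a}\|X\|_p$. We shall choose a large $L$, then a small $\eta$, then a small $g_0$, and finally let $\eps\to0$. Constants $C_0$ depend on none of these parameters, while constants $C,c$ may depend on $L$. A quantity is $O(g^\infty)$ if it is $O(g^a)$ for every $a$.

\section{The one-loop flow}\label{sec:flow}

\subsection{Definition}
Let $a(k)$ be a function of $k=(k_0,p)\in\R^{1+d}$, smooth away from the origin and parabolically homogeneous of degree $-2\omega$. Its residue is
\[
\res a=\frac1{\log R}\int_{1<|k|<R}a(k)\,\frac{dk}{(2\pi)^{d+1}}\;,
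\]
which does not depend on $R>1$. As $a(k)\,dk$ is invariant under dilations, the domain can be replaced by $\{1<|p|<R\}$. The residue vanishes if $a$ is a $k$-derivative of a homogeneous function. It also vanishes if $a$ is the symbol of a causal operator, as one sees by integrating over $k_0$ first and closing the contour.

Let $\cP$ be a formal pseudodifferential operator, with symbol $\sum_ja_j(z,k)$ and $a_j$ homogeneous of degree $j$ in $k$. We set $\res\cP(z)=\res a_{-2\omega}(z,\cdot)$. This is a parabolic version of the Wodzicki residue density. Let $\zeta$ be a white noise of covariance $\Sigma$. For $X=\cP\zeta$ and $X'=\cP'\zeta$, the logarithmically divergent part of $\E[X\otimes X']$ is defined as
\[
\langle X\otimes X'\rangle=\res(\cP\,\Sigma\,\cP'^*)\;.
\]
By the composition formula for symbols and the vanishing of $\res$ on $k$-derivatives, the bracket commutes with multiplication by smooth functions and with differentiation in $z$. Next, let $\Theta,\Theta'$ be quadratic expressions in such fields, with constant coefficients. Wick's formula writes $\int\mathrm{Cov}(\Theta(0),\Theta'(z))\,dz$ as an integral over one momentum $k$. We denote the residue of the integrand by $\langle\Theta;\Theta'\rangle$.

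Now let $\cF\in\fM$ have a small linear part. For a smooth background $\phi$, the linearised equation
\begin{equation}\label{linearised}
X=K*\big(D\cF(\phi)X+\zeta\big)
\end{equation}
has a unique formal solution $X=\cP\zeta$. With $\Theta=\frac12D^2\cF(\phi)(X,X)$, we set
\begin{equation}\label{betagamma}
\beta(\cF,\Sigma)(\phi)=\langle\Theta\rangle\;,\qquad\gamma(\cF,\Sigma)=\langle\Theta;\Theta\rangle\big|_{\phi=0}\;.
\end{equation}
In the symbol that defines $\langle\Theta\rangle$, a monomial in $\phi$ of dimension $j$ is multiplied by a function of $k$ of degree $-\omega-j$. Hence $\beta(\cF,\Sigma)\in\fM$. Both $\beta$ and $\gamma$ are analytic in $(\cF,\Sigma)$, so \eqref{flow} has a solution for small times.

In the computations below we integrate over $k_0$ first, which amounts to working with equal-time covariances.

\subsection{The KPZ and \texorpdfstring{$\Phi^4$}{Phi4} equations}

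\begin{proof}[Proof of Corollary~\ref{corKPZ}]
Here $\cD=\nabla$. All the fields involved are gradients, so the term $\partial_1\phi_2-\partial_2\phi_1$ in $\fM$ plays no role, and the state of the flow is a triple $(\nu,Q,\Sigma)$. We have $X=\nabla y$ and $\Theta=\langle\nabla y,Q\nabla y\rangle$, where
\[
\partial_ty=\nabla\cdot\nu\nabla y+2\langle Q\phi,\nabla y\rangle+\zeta\;.
\]
A linear change of coordinates reduces the computation to $\nu=\mathrm{Id}$ and produces the factor $(\det\nu)^{-1/2}$. If $\phi$ is constant, the equal-time spectrum of $y$ is $\hat C=\Sigma/2|p|^2$, whatever the constant. Thus $\dot Q=0$. If $\phi=Hx$ with $H$ symmetric, the spectrum solves $2|p|^2\hat C=\Sigma-2\nabla_p\cdot(HQp\,\hat C)$. Its term of first order in $H$ is
\[
\Sigma\Big(\frac{\langle p,HQp\rangle}{|p|^6}-\frac{\tr HQ}{2|p|^4}\Big)\;.
\]
The average of $\langle p,Qp\rangle\langle p,Bp\rangle$ over the unit circle is $\frac18(\tr Q\tr B+2\tr QB)$. Therefore $\langle\Theta\rangle=\frac\Sigma{16\pi}\tr\big((2Q^2-Q\tr Q)H\big)$, which is the first equation of \eqref{wolf}. Finally, $\langle\Theta;\Theta\rangle$ is the coefficient of $\log R$ in
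\[
2\int_{1<|p|<R}\langle p,Qp\rangle^2\int_\R\Big(\frac\Sigma{2|p|^2}\Big)^2e^{-2|p|^2|t|}\,dt\,\frac{dp}{(2\pi)^2}\;,
\]
and the same average gives the second equation.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corPhi}]
For $\cF=-\lambda\phi^3$ we have $\Theta=-3\lambda\phi X^2$. Thus $\gamma=0$, and $\beta$ is a multiple of $\phi^3$ which can be computed for constant $\phi$. The spectrum of $X$ is then $\frac12(|p|^2+3\lambda\phi^2)^{-1}$. Since
\begin{equation}\label{shell}
\int_{1<|p|<R}|p|^{-4}\frac{dp}{(2\pi)^4}=\frac{\log R}{8\pi^2}\;,
\end{equation}
we obtain $\dot\lambda=-9\lambda^2/16\pi^2$.
\end{proof}

\subsection{The Yang--Mills equation}

We use the background field method of the physics literature, see \cite{Oka}. Since the bracket involves no cutoff, all the manipulations are identities between formal symbols.

\begin{proof}[Proof of Corollary~\ref{corYM}]
For a space-time connection $\mathbf A=(A_0,A)$, write $D_a=\partial_a+\ad_{A_a}$ and $F_{ab}=\partial_aA_b-\partial_bA_a+[A_a,A_b]$. Indices $i,j,l$ are spatial and are summed when repeated. In terms of $\cE=\partial_t-\Delta-\cF$, the flow reads
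\[
\dot\cE=\langle\Theta\rangle\;,\qquad\dot\Sigma=\langle\Theta;\Theta\rangle\;,\qquad\text{where now}\quad\Theta=\tfrac12D^2\cE(X,X)\;,\quad D\cE\,X=\zeta\;.
\]
Consider the family in which $\Sigma$ is scalar and
\begin{equation}\label{family}
\cE_i=a_1F_{0i}-a_2D_jF_{ji}\;,\qquad A=Z\phi\;,\qquad A_0=\alpha\,\partial_jA_j\;.
\end{equation}
Equation \eqref{YM} is the case where all five parameters equal $1$. We claim that the flow is tangent to this family, and that $\vartheta=\Sigma/(2a_1a_2)$ satisfies
\begin{equation}\label{eleven}
\dot\vartheta=\frac{11}3\,\frac{c_\fg}{8\pi^2}\,\vartheta^2\;.
\end{equation}
The corollary then follows with $\kappa=a_2/a_1$ and $a=1/a_1$, because $\Sigma/a_1^2=2\kappa\vartheta$ and $\vartheta(0)=\frac12$.

The flow is covariant under rescalings of the field, of time and of the equation, and these leave $\vartheta$ unchanged. It is thus enough to prove the claim when $a_1=a_2=Z=1$ and $\Sigma=2\vartheta$. We regard $\cE$ as a function of $\mathbf A$ and put $\mathbf X=(\alpha\partial_jX_j,X)$.

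\medskip\noindent\emph{First step: change of gauge.}
Let $\theta$ solve $(D_0-D_jD_j)\theta=X_0-D_jX_j$, and define $\mathbf Y$ by $Y_a=X_a-D_a\theta$. Then $Y_0=D_jY_j$. Gauge covariance gives $D\cE(\mathrm d_{\mathbf A}\theta)=[\cE,\theta]$, so that
\begin{equation}\label{Yeq}
D\cE\,\mathbf Y=\zeta-[\cE,\theta]\;.
\end{equation}
Differentiating the covariance identity in the direction $\mathbf U=\frac12(\mathbf X+\mathbf Y)$, we get
\begin{equation}\label{ward}
\Theta(\mathbf X)=\Theta(\mathbf Y)-D\cE\big([\mathbf U,\theta]\big)+[\zeta,\theta]-\tfrac12\ad_\theta^2\cE\;.
\end{equation}
We take the bracket of each term, using equivariance under $O(4)$ and under constant gauge transformations.

The bracket $\langle[U_i,\theta]\rangle$ has dimension one, so it is a multiple of $A_i$. The bracket $\langle[U_0,\theta]\rangle$ has dimension two and is a multiple of $\partial_jA_j$. Indeed, its quadratic part has components proportional to $\tr(\ad_{e_a}\ad_{A_j}\ad_{A_j})$, which vanish by antisymmetry. The second term of \eqref{ward} therefore only moves $Z$ and $\alpha$. The third has zero bracket by causality. The fourth gives $\frac u2\cE$, where the scalar $u=-\langle\ad_\theta^2\rangle$ is computed at $\mathbf A=0$.

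Write $\mathbf Y^0$ for the solution of \eqref{Yeq} without the term $[\cE,\theta]$. Since $\cE$ has dimension three, this term affects $\langle\Theta(\mathbf Y)\rangle$ only to first order, with a coefficient computed at $\mathbf A=0$. Hence $\langle\Theta(\mathbf Y)\rangle=\langle\Theta(\mathbf Y^0)\rangle+v\cE$ for a scalar $v$. Finally, $\langle\Theta(\mathbf Y^0)\rangle$ is a gauge covariant differential polynomial in $\mathbf A$ of dimension three. Choosing a gauge in which $\mathbf A$ vanishes at a given point shows that it is determined by its linear part. It is thus of the form $b_1F_{0i}-b_2D_jF_{ji}$. This proves tangency, with $\dot a_r=b_r+\frac u2+v$ for $r=1,2$.

At $\mathbf A=0$, \eqref{ward} says that $\Theta(\mathbf X)=\Theta(\mathbf Y^0)+[\zeta,\theta]$ up to a total derivative. One of the two Wick pairings in $\langle[\zeta,\theta];[\zeta,\theta]\rangle$ vanishes by causality, and the other equals $\Sigma u$. For a constant $e\in\fg^4$ we have $e\cdot[\zeta,\theta]=-\zeta\cdot[e,\theta]$. By Gaussian integration by parts, taking the covariance with the integral of this quantity is the same as differentiating in the direction $\delta\zeta=-\Sigma[e,\theta]$. Comparison with \eqref{Yeq} gives $\langle\Theta(\mathbf Y^0);[\zeta,\theta]\rangle=\Sigma v$. Writing $\langle\Theta(\mathbf Y^0);\Theta(\mathbf Y^0)\rangle=\Sigma b_0$, we find $\dot\Sigma=\Sigma(b_0+u+2v)$, and therefore
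\[
\dot\vartheta/\vartheta=b_0-b_1-b_2\;.
\]

\medskip\noindent\emph{Second step: the three constants.}
Drop the superscript of $\mathbf Y^0$. Substituting $Y_0=D_jY_j$ gives
\[
D_0Y_i-D_jD_jY_i-2[F_{ij},Y_j]=\zeta_i\;,\qquad\Theta_i=[Y_j,D_iY_j-2D_jY_i]\;.
\]
Take $A_0=0$ and $A$ proportional to $e^{\lambda t+\mathrm iq\cdot x}$, with $q\cdot A=0$. To first order in $A$, the equal-time covariance of $Y_i$ and $Y_j$ has matrix element $2\mathrm i\vartheta\,w(p)\ad_{m_{ij}}$ between the momenta $p_\pm=p\pm q/2$. Here $m_{ij}=\delta_{ij}\,p\cdot A+q_iA_j-q_jA_i$ and
\[
w(p)=\frac{|p_+|^{-2}+|p_-|^{-2}}{\lambda+|p_+|^2+|p_-|^2}=\frac1{|p|^4}\Big(1-\frac{\lambda+|q|^2}{2|p|^2}+\frac{(p\cdot q)^2}{|p|^4}+O(|p|^{-4})\Big)\;.
\]
It follows that $\E[Y_j,\partial_lY_i]$ has integrand $-2\vartheta c_\fg\,w(p)\,p_{+,l}\,m_{ij}$. The terms of $\Theta$ in which $A$ appears explicitly have no residue at this order. Discarding terms that are odd in $p$, the integrand of $\E\Theta_i$ is
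\[
-2\vartheta c_\fg\,w(p)\big(2p_i\,p\cdot A+|q|^2A_i\big)\;.
\]
On the unit sphere, $p_i\,p\cdot A$ has average $A_i/4$, and $p_i\,(p\cdot A)(p\cdot q)^2$ has average $|q|^2A_i/24$. With $b=\vartheta c_\fg/8\pi^2$, we deduce from \eqref{shell} that $b_1=\frac12b$ and $b_2=-\frac53b$.

At $\mathbf A=0$, the integral of $e_a\cdot\Theta_i$ is the quadratic form in $Y$ with Hermitian symbol $-\mathrm i\ad_{e_a}\otimes(p_i\delta_{jl}-p_j\delta_{il}-p_l\delta_{ij})_{jl}$. For fixed $i$ and $a$, the trace of its square is $2c_\fg(|p|^2+p_i^2)$, with spherical average $\frac52c_\fg|p|^2$. The covariance of $Y$ is $\vartheta|p|^{-2}e^{-|p|^2|t|}$. Hence $\Sigma b_0=5\vartheta b$, that is $b_0=\frac52b$. Since $\frac52-\frac12+\frac53=\frac{11}3$, we have proved \eqref{eleven}.
\end{proof}

\section{Effective forces}\label{sec:forces}

\subsection{The renormalisation map}

We use the truncation of the heat kernel from \cite{Hai14,HL}. Let $G_+$ agree with $G$ near the origin, be smooth elsewhere, even in $x$ and supported in $\{t\ge0,\,|z|\le1\}$, and annihilate polynomials of degree at most $20$. It is obtained by cutting off $G$ and adding a smooth function. We set
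\[
\chi=\delta-(\partial_t-\Delta)G_+\;,\qquad\Gamma=K*(\delta-\chi_L*\chi_L)\;.
\]
The filter $\chi$ is smooth, causal and supported in the unit ball, and it preserves polynomials of degree at most $20$. Since $G*(\delta-\chi*\chi)=G_+*(\delta+\chi)$, the kernel $\Gamma$ is causal, supported in $\{|z|\le2L\}$, and annihilates these polynomials. If $d=2$, both $K$ and $\Gamma$ also annihilate functions of $t$ alone.

The kernels $P^{(i)}=\chi*\chi_{L^{-1}}*\dots*\chi_{L^{1-i}}$ are supported in $\{|z|\le2\}$. Each of their derivatives is bounded uniformly in $i$. Indeed, $|\hat\chi(k)|\le e^{C_0(|k|\wedge1)}$, so that $|\hat P^{(i)}(k)|\le C_0(1+|k|)^{C_0}|\hat\chi(k)|$.

Put $|\phi|(z)=|\phi(z)|$ if $d=2$, and $|\phi|(z)=|\phi(z)|+|\nabla\phi(z)|$ if $d=4$. Let $\cX$ be the space of continuous functions $\R^{1+d}\to E\otimes\mathbf C$, with continuous gradient if $d=4$, such that $\|\phi\|=\sup|\phi|$ is finite. Convolution with $\Gamma$ maps $L^\infty$ into $\cX$.

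\begin{definition}
Let $\fB$ be the space of holomorphic maps $F$ from the open unit ball of $\cX$ to $E'\otimes\mathbf C$ which are real on real fields, depend only on the restriction of $\phi$ to $\{t\le0\}$, and satisfy
\[
\|F\|=|F(0)|+\sup_{\phi\ne\phi'}\frac{|F(\phi)-F(\phi')|}{\sup_ze^{-|z|}|\phi-\phi'|(z)}<\infty\;.
\]
A \emph{force} is a family $(F_z)_{z\in\R^{1+d}}$ in $\fB$. It acts by $F[\phi](z)=F_z(\phi(z+\cdot))$, and we set
\[
\|F\|_\infty=\sup_z\|F_z\|\;,\qquad|F|_z=\sup_{|z'-z|\le1}\|F_{z'}\|\;,\qquad[F]_z=\sup_{z'}e^{-|z'/L-z|}\|F_{z'}\|\;.
\]
\end{definition}

Elements of $\fB$ are identified with translation invariant forces, and functions with forces that do not depend on $\phi$. A \emph{restricted} force acts only on fields vanishing for $t\le0$, and its norms are computed on such fields. All our kernels are causal, so Lemmas~\ref{lem:R} and~\ref{lem:av} hold for restricted forces with the same proofs.

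Let $\phi^L(z)=L^{-1}(\chi*\phi)(z/L)$. The renormalisation map $\cR$ is defined by
\begin{equation}\label{defR}
(\cR F)[\phi]=L^\omega\,\chi*\big(v(L\,\cdot)\big)\;,\qquad\text{where}\quad v=F[\phi^L+\Gamma*v]\;.
\end{equation}
Setting $\Gamma=0$ in this formula defines a linear map $\cS$. The kernels $\Gamma$ at successive scales form a telescopic sum. Hence $\cR^i$ and $\cS^i$ are given by the same formulae with $(L,\chi)$ replaced by $(L^i,P^{(i)})$.

\begin{lemma}\label{lem:R}
If $L$ is large, there is $\eta_0>0$ such that $\cR$ is well defined and analytic on $\{\|F\|_\infty<\eta_0\}$, with $D\cR(0)=\cS$. On this set, for $1\le a\le4$,
\[
|D\cR(F)X|_z\le C_0L^\omega[X]_z\;,\qquad|D^a\cR(F)(X_1,\dots,X_a)|_z\le C\prod_i[X_i]_z\;.
\]
Moreover $\cR(F+c)=\cR F+L^\omega c$ for every constant $c\in E'$.
\end{lemma}

\begin{proof}
Let $F\in\fB$, $\|\phi\|\le\frac12$ and $1\le j\le5$. By Cauchy's formula, $D^jF(\phi)$ is bounded by $C_0\|F\|$ when one argument is measured with the weight $e^{-|z|}$ and the others in $\cX$. Split each argument smoothly into pieces supported in shells of unit width, and put the weight on the outermost piece. Summing over the shells gives
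\begin{equation}\label{multi}
|D^jF(\phi)(u_1,\dots,u_j)|\le C_0\|F\|\prod_i\sup_ze^{-|z|/6}|u_i|(z)\;.
\end{equation}
We have $\|\phi^L\|\le C_0/L$ on the unit ball. For small $\eta_0$ the equation for $v$ is therefore a contraction in $L^\infty$, and $v$ is analytic in $(F,\phi)$. By \eqref{multi}, the linearised map $u\mapsto DF\,(\Gamma*u)$ also has norm at most $\frac12$ on the functions bounded by a multiple of $e^{j|\cdot/L-z|}$, for $j\le5$.

Now differentiate the equation in the directions $X_i$, and in at most one direction of $\phi$ bounded by $e^{|\cdot-z|}$. By induction and \eqref{multi}, a derivative of $v$ of total order $j$ is bounded by $Ce^{j|\cdot/L-z|}\prod_i[X_i]_z$. This gives the second estimate. The first is immediate for $F=0$, and follows in general from the second after decreasing $\eta_0$. The last assertion holds because $\Gamma$ annihilates constants.
\end{proof}

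\subsection{Local part of a force}

For a smooth $\phi$ with bounded derivatives, put $\phi_{(s)}=s\phi(s\,\cdot)$.

\begin{lemma}\label{lem:loc}
For $F\in\fB$ there is a unique differential polynomial $\Loc F$ of dimension at most $\omega$ such that, as $s\to0$,
\begin{equation}\label{loc}
\sup\big|F[\phi_{(s)}]-(\Loc F)(\phi_{(s)})\big|\le C_\phi\|F\|s^{\omega+1}\;.
\end{equation}
Its coefficients are bounded by $C_0\|F\|$, and $\|\cS F-\cS\Loc F\|\le C_0L^{-1}\|F\|$. If $\|F\|<\eta_0$, then $\Loc\cR F=\Loc\cS F$, and this polynomial is obtained from $\Loc F$ by multiplying the terms of dimension $j$ by $L^{\omega-j}$.
\end{lemma}

\begin{proof}
Expand $F$ to order $\omega$ around the zero field, and then expand the field around the base point. By \eqref{multi}, the multilinear terms can be evaluated on polynomials. The terms of dimension at most $\omega$ form $\Loc F$, and all remainders are $O(s^{\omega+1})$.

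Apply this with $s=1/L$ to $\chi*\phi$, whose derivatives at a point are controlled by the values of $\phi$ within distance one. The expansion can be differentiated once in $\phi$, because \eqref{multi} allows for the growth $e^{|z|/L}$. Multiplying by $L^\omega$ gives the bound on $\cS F-\cS\Loc F$.

Finally, \eqref{loc} and the vanishing moments of $\Gamma$ give $\Gamma*F[(\phi_{(s)})^L]=O(s^{\omega+1})$. Hence the solution of \eqref{defR} is $v=F[(\phi_{(s)})^L]+O(s^{\omega+1})$. Since $\chi$ preserves polynomials, the last claim follows.
\end{proof}

We write $\Loc_\omega F\in\fM$ for the part of dimension $\omega$. Call a force \emph{symmetric} if it intertwines the maps $\phi\mapsto-\phi(t,-x)$ and $v\mapsto(-1)^\omega v(t,-x)$. All elements of $\fM$ are symmetric, and $\cR$ commutes with this symmetry. If $F\in\fB$ is symmetric, then $\Loc F$ only has terms of dimensions $\omega$ and $\omega-2$. The latter are constants if $d=2$ and of the form $M\phi$ if $d=4$. This is the reason why one counterterm is enough.

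The next lemma shows that the initial time needs no counterterm.

\begin{lemma}\label{lem:bdry}
Let $H$ be a restricted force with $H[0]=0$ and $\|H_z\|\le(1+t)^{-3}$ for $t\ge0$. Then $\|\cS^iH\|_\infty\le C_0L^{-i}$.
\end{lemma}

\begin{proof}
Put $r=L^i$. By causality $H_z=0$ for $t\le0$. The function $P^{(i)}*\phi$ is smooth and vanishes for $t\le0$. Hence, up to time $t$, the field $r^{-1}(P^{(i)}*\phi)(\cdot/r)$ is bounded by $C_0r^{-3}t$ times the local size of $\phi$. It follows that $\|\cS^iH\|_\infty\le C_0r^{\omega-3}\int_0^\infty(1+t)^{-2}r^{-2}\,dt\le C_0r^{-2}$.
\end{proof}

\section{Stochastic estimates}\label{sec:stoch}

Let $\ell_n=\eps L^n$, and let $N$ be the largest integer with $\ell_N\le1$. By \emph{level $n$} we mean the units \eqref{units} with $\ell=\ell_n$. Both $\cR$ and $\cS$ raise the level by one. We never go beyond level $N$, so the torus always has side at least one.

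\subsection{Averaging}

Let $X$ be a force which is a function of the white noise. We write $X^{z,R}$ for the same function evaluated after the noise has been resampled outside the ball of centre $z$ and radius $R$ in $\R\times\T$. For $*=p$, $\psi_1$ or $\psi_2$, we set
\[
\tn X_*=\sup_z\big\||X|_z\big\|_*+\sup_z\sup_{R\ge1}R^{100}\big\||X-X^{z,R}|_z\big\|_*\;.
\]
The quantity $[X]_z$ is bounded by an exponentially weighted sum of the $|X|_{z'}$ over a unit lattice. Hence the maps $D^a\cR(F)$ are bounded for these norms, with exponents given by H\"older's inequality. For stationary $X,Y$, let $\dd{X,Y}$ be the symmetric part of the matrix
\[
\int_{\R\times\T}\mathrm{Cov}\big(X[0](0),Y[0](z)\big)\,dz\;.
\]

\begin{lemma}\label{lem:sum}
Let $X,X_i$ be centred random functions and $u$ a deterministic function on $\R\times\T$.
\begin{enumerate}
\item[(a)] If $*=\psi_2$ or $*\in[2,100]$, then $\|\int uX\|_*\le C_0\|u\|_{L^2}\tn X_*$. For every $p\ge2$, one has $\|\int uX\|_p\le C_0(\sqrt p\,\|u\|_{L^2}+p\|u\|_{L^\infty})\tn X_{\psi_1}$.
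\item[(b)] For $2\le a\le4$, the joint cumulant of $X_1(0),X_2(z_2),\dots,X_a(z_a)$, multiplied by $1+\max|z_i|$, has $L^1$ norm at most $C_0\prod_i\tn{X_i}_a$.
\item[(c)] Suppose that $X$ is stationary, $|X|\le1$ and $\tn X_{\psi_2}\le1$. Let $\mu_R$ be the uniform probability density on the ball of radius $R\ge1$, with $10R$ less than the side of the torus. Then, for $p\ge2$,
\[
\Big\|\int uX\Big\|_p\le C_0\sqrt p\Big(\big(|\dd{X,X}|+R^{-1}\big)^{1/2}\|u\|_{L^2}+\|u-\mu_R*u\|_{L^2}\Big)+C_0pR^{2\omega}\|u\|_{L^\infty}\;.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X_R(z)$ be the conditional expectation of $X(z)$ given the noise within distance $R$ of $z$. Then $X$ is the sum over dyadic $R$ of the centred fields $X_R-X_{R/2}$, with $X_{1/2}=0$. Each has norm $O(R^{-100}\tn X)$ and depends on the noise within distance $R$.

The integral of $u$ against such a field is an average of Riemann sums over the translates of a lattice of parabolic mesh comparable to $3R$. If $R$ exceeds a third of the side of the torus, we use a single point in space. Each Riemann sum has independent terms. The inequalities of Hoeffding, Marcinkiewicz--Zygmund and Bernstein now give (a), with an extra factor at most $R^{2\omega}$ which is harmless in the sum over $R$. A joint cumulant of such fields vanishes unless the distances between the points are at most a multiple of the largest range. This gives (b).

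For (c), the proof of (a) allows us to replace $X$ by $X_R$, and then by $Y=\mu_R*X_R$. By (b), the variance of $Y(z)$ is at most $C_0R^{-2\omega}(|\dd{X,X}|+R^{-1})$. It remains to apply Bernstein's inequality for bounded variables to the Riemann sums.
\end{proof}

\begin{lemma}\label{lem:av}
Let $X$ be a centred random force, $i\ge0$, and $*=\psi_2$ or $*\in[2,100]$. Let $F,F'\in\fB$ have norm less than $\eta_0$ and vanish at $0$. Then
\begin{gather}
\tn{\cS^iX}_*\le C\tn X_*\;,\qquad\tn{\cS^i(X-X[0])}_*\le CL^{-i}\tn X_*\;,\label{av1}\\
\tn{\cS^i\big(D\cR(F)-D\cR(F')\big)X}_*\le CL^{-i}\|F-F'\|\,\tn X_*\;,\label{av2}\\
\big\||\cS^iX|_z\big\|_p\le C\big(\sqrt p+pL^{-i}\big)\tn X_{\psi_1}\;,\qquad p\ge2\;.\label{av3}
\end{gather}
\end{lemma}

\begin{proof}
Let $i\ge1$, $r=L^i$ and $P=P^{(i)}$. For $R\ge10$, resampling outside a ball of radius $R$ changes $\cS^iX$ near its centre by at most $Cr^\omega(rR)^{-100}\tn X_*$ in norm. Hence only $|\cS^iX|_z$ needs to be estimated.

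Expand $X$ in powers of the field. Its argument is of size $C/r$, so the remainder after order $\omega$ contributes $Cr^{-1}\tn X$. In the term of order $j\le\omega$, split $\phi$ into its restriction to a box containing the ball of radius $10$ around $z$, and the rest. For restricted forces the box is intersected with $\{t\ge0\}$. The rest contributes $Cr^\omega e^{-r}\tn X$. What remains is a $j$-linear form with kernel
\[
(z_0,\dots,z_j)\mapsto\frac{r^{-j}}{j!}\int r^{-\omega}P(z_0-z'/r)\;D^jX[0]\big(P(\cdot/r-z_1),\dots,P(\cdot/r-z_j)\big)(z')\,dz'\;.
\]
This kernel and each of its derivatives have the form $r^{-j}\int uY$. Here $Y$ is centred, $\tn Y\le C\tn X$, $\|u\|_{L^2}\le C$, $\|u\|_{L^\infty}\le Cr^{-\omega}$, and the support of $u$ meets boundedly many periods. Lemma~\ref{lem:sum}(a) and Sobolev embedding in the variables $z_0,\dots,z_j$ give \eqref{av1} and \eqref{av3}.

Now let $Y=(D\cR(F)-D\cR(F'))X$. By Lemma~\ref{lem:R}, $\tn Y\le C\|F-F'\|\tn X$, so \eqref{av1} takes care of $Y-Y[0]$. By \eqref{defR}, $Y[0]=(\kappa*X[0])(L\,\cdot)$ for a kernel with $|\kappa(z)|\le C\|F-F'\|e^{-|z|/L}$. Every term of $\kappa$ contains a factor $\Gamma$, so $\int\kappa=0$. Therefore $\cS^iY[0]$ and its derivatives are of the form $\int uX[0]$ with $\|u\|_{L^2}\le Cr^{-1}\|F-F'\|$, and \eqref{av2} follows.
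\end{proof}

\subsection{The sequence of effective forces}

The substitution $\phi=a\phi'$ replaces $\cF$ by $a^{-1}\cF(a\,\cdot)$ and $\hat g$ by $a^{-2}\hat g$, and it is compatible with \eqref{flow}. Since $\cF$ has no linear part, we may assume from now on that its coefficients satisfy $|\cF|\le\eta^2$.

Fix matrices $M_0,\dots,M_N$ with $|M_n|\le\sqrt g$, all zero if $d=2$. They will be chosen in Section~\ref{sec:coupl}. At each level we define a deterministic $\bar F_n\in\fB$, a stationary centred force $W_n$, and a restricted force $W_n^+$. The last one corresponds to switching on the noise at time zero. We start from
\[
\bar F_0=\cF(\phi)+M_0\phi\;,\qquad W_0=\sqrt g\,\varrho*\xi\;,\qquad W_0^+=\one_{t>0}W_0\;.
\]
Let $\tau$ be the radial retraction onto the ball of radius $\eta$, applied at each point $z$. It is $2$-Lipschitz. We truncate the fluctuations by
\[
\tilde W_n=\tau W_n\;,\qquad\tilde W_n^+=\one_{t>0}\,\tau\big(W_n^++\tilde W_n-W_n\big)\;,
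\]
where the second $\tau$ refers to the restricted norm. With $H_n=\cR(\bar F_n+\tilde W_n)$ and $H_n^+=\cR(\bar F_n+\tilde W_n^+)$, we set
\begin{equation}\label{rec}
\begin{aligned}
W_{n+1}&=H_n-\E H_n\;,\qquad W_{n+1}^+=H_n^+-\E H_n-\E(H_n^+-H_n)[0]\;,\\
\bar F_{n+1}&=\E H_n-\E H_n[0]+(M_{n+1}-M'_{n+1})\phi\;.
\end{aligned}
\end{equation}
Here $M'_{n+1}$ is the coefficient of $\phi$ in $\Loc\E H_n$. The law of the noise is symmetric, so all the expectations are symmetric forces. We can therefore define the running coefficients by
\[
\Loc\bar F_n=\cF_n(\phi)+M_n\phi\;,\qquad\cF_n\in\fM\;,\qquad\Sigma_n=\dd{W_n,W_n}\;.
\]
From here on, subscripts of $\cF$ and $\Sigma$ refer to levels. In particular $\Sigma_0=g\,\mathrm{Id}$.

By induction, $W_n^+=0$ for $t\le0$. We also have $\|\tilde W_{n,z}^+-\tilde W_{n,z}\|\le2\|W_{n,z}^+-W_{n,z}\|$. Say that $(n,z)$ is \emph{large} if $\|W_{n,z}\|>\eta$ or $\|W^+_{n,z}\|>\eta$. The truncations act only at large points. Finally, we put
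\[
\sA_n=D\cR(\bar F_n)\;,\qquad S_n=H_n-\cR\bar F_n-\sA_n\tilde W_n\;,\qquad m=\lceil|\log g|^3\rceil\;,
\]
and define $S_n^+$ in the same way. Note that $L^{-c\sqrt m}$ and $L^{Cm}e^{-c\eta^2/g}$ are both $O(g^\infty)$.

\begin{proposition}\label{prop:apriori}
Suppose that $\|\bar F_k\|\le\eta$ and $|\Sigma_k|\le2g$ for all $k<n$. Then
\begin{equation}\label{apriori}
\tn{W_n}_{\psi_2}+\tn{W_n^+}_{\psi_2}\le C\sqrt g\;,\qquad\big\||W_n^+-W_n|_z\big\|_{\psi_2}\le C\sqrt g\,(1+t)^{-50}\quad\text{for }t\ge0\;.
\end{equation}
\end{proposition}

\begin{proof}
We prove by induction that the $\psi_2$ norms of $|W_n|_z$ and $|W_n^+|_z$ are at most $C_1\sqrt g$, and that the bounds on differences in \eqref{apriori} hold with a constant $C_2$. Both claims are clear for $n=0$. Within this proof, constants $C$ do not depend on $C_1$ or $C_2$.

\medskip\noindent\emph{First step: locality.}
Let $\delta_k(R)$ be the largest $\psi_2$ norm of $|W_k-W_k^{z,R}|_z$, of the same quantity for $W_k^+$, and of $|W_k^+-W_k|_z$ at points with $t\ge R^2$. Apply the first estimate of Lemma~\ref{lem:R} to \eqref{rec}, and bound $[\,\cdot\,]_z$ by a sum over a unit lattice. Splitting this sum at $|z'/L-z|=R/2$ gives, for $R\ge1$,
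\[
\delta_n(R)\le C_0L^{3\omega}\,C_2\sqrt g\,(LR/2)^{-100}+CC_1\sqrt g\,e^{-R/4}\;.
\]
This is at most $C_2\sqrt g\,R^{-100}$ if $L$ is large and $C_2=CC_1$.

By Lemma~\ref{lem:R} and the induction hypothesis, we also have $\tn{S_k}_{\psi_1}+\tn{S_k^+}_{\psi_1}\le CC_2^2g$ for $k<n$. Moreover, a unit ball contains a large point of level $k<n$ with probability at most $Ce^{-c\eta^2/C_1^2g}$.

\medskip\noindent\emph{Second step: looking back $m$ levels.}
Let $n'=\max(n-m,0)$. Iterating \eqref{rec}, we obtain
\begin{equation}\label{duh}
W_n=Y_n+\sum_{k=n'}^{n-1}\cS^{n-k}(\tilde W_k-W_k)\;,
\end{equation}
where, up to a deterministic error $O(g^\infty)$,
\[
Y_n=\cS^{n-n'}W_{n'}+\sum_{k=n'}^{n-1}\cS^{n-k-1}\big((\sA_k-\cS)\tilde W_k^\circ+S_k^\circ\big)\;.
\]
Let $2\le p\le\eta/g$. We claim that the first term of $Y_n$ contributes at most $C\sqrt{pg}$ to $\||Y_n|_z\|_p$. If $n'=0$, it is a smooth Gaussian field and the claim is clear. Otherwise, put $r=L^m$. By \eqref{av1}, we may replace $W_{n'}$ by $W_{n'}[0]$. We then apply Lemma~\ref{lem:sum}(c), with $R=r^{1/4}$, to $\cS^mW_{n'}[0]$ and to its derivatives. The term containing $|\Sigma_{n'}|\le2g$ gives $C\sqrt{pg}$, and all others are $O(g^\infty)$.

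For the sum we use \eqref{av2} with $F'=0$, and \eqref{av3}. Altogether,
\[
\big\||Y_n|_z\big\|_p\le C\sqrt{pg}+CC_2\eta\sqrt{pg}+CC_2^2g\,(m\sqrt p+p)\;.
\]
If $\eta$ and $g$ are small in terms of $C_2$, the right hand side is at most $C\sqrt{pg}$. Consequently
\begin{equation}\label{tail}
\mathbb P(|Y_n|_z>s)\le Ce^{-s^2/Cg}\;,\qquad0\le s\le\sqrt\eta\;.
\end{equation}

\medskip\noindent\emph{Third step: the initial time.}
By \eqref{rec}, $\E W_{k+1}^+=\cS\,\E W_k^++Z_k-Z_k[0]$, where
\[
Z_k=\E\big[(\sA_k-\cS)(\tilde W_k^+-\tilde W_k)+S_k^+-S_k+\cS(\tilde W_k^+-W_k^+-\tilde W_k+W_k)\big]\;.
\]
The induction hypothesis gives $\|Z_{k,z}\|\le(CC_2\eta+o(1))\sqrt g\,(1+t)^{-3}$ for $t\ge0$. Lemma~\ref{lem:bdry} then shows that $\|\E W_n^+\|_\infty\le\sqrt g$.

The centred part of $W_n^+$ is treated as in the second step, with one change when $n'>0$. Before applying Lemma~\ref{lem:sum}(c), we replace $W^+_{n'}[0]$ by $\one_{t>0}W_{n'}[0]$. The error coming from times $t\ge r$ is $O(\sqrt p\,r^{\omega-50})$ by the first step. The error coming from $0\le t\le r$ is $O(\sqrt p\,r^{-1/2})$ by Lemma~\ref{lem:sum}(a). The indicator is then absorbed into the test function $u$, which still satisfies $\|u-\mu_R*u\|_{L^2}\le CR/r$. Thus \eqref{duh} holds for $W_n^+$, with a term $Y_n^+$ that obeys \eqref{tail}.

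\medskip\noindent\emph{Fourth step: removal of the truncation.}
In the original units, let $B_k$ be the ball around $z$ of radius $\ell_n+2\sum_{j=k+1}^n\ell_j\le5\ell_n$. If no $B_k$ with $k<n$ contains a large point of level $k$, then the sum in \eqref{duh} vanishes near $z$. Otherwise, take the lowest level $k$ for which there is such a point. At this point $W_k=Y_k$ and $W_k^+=Y_k^+$, so one of these has norm greater than $\eta$. By \eqref{tail} and a union bound,
\[
\mathbb P\big(|W_n|_z\vee|W_n^+|_z>s\big)\le Ce^{-s^2/Cg}+C\eps^{-2\omega}e^{-\eta^2/Cg}\;,\qquad s\le\sqrt\eta\;.
\]
Now $\eps^{-2\omega}=e^{2\omega\hat g/g}$, so for small $g_0$ the last term is at most $Ce^{-\eta^2/2Cg}$. Moreover, $W_n$ and $W_n^+$ are bounded by $C\eta$ for $n\ge1$, by \eqref{rec}. Hence the probability is at most $Ce^{-s^2/Cg}$ for \emph{all} $s$. As $C$ does not depend on $C_1$, we can fix $C_1$ in terms of $L$ and $\varrho$ so that the induction closes.
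\end{proof}

\section{Flow of the coefficients}\label{sec:coupl}

In this section, $O(\cdot)$ applied to a random force refers to the norms $\tn\cdot_p$. Only products of at most four factors occur, so exponents $p\le100$ are enough. We set
\[
\sB_n=\tfrac12D^2\cR(\bar F_n)\;,\qquad\sC_n=\tfrac16D^3\cR(\bar F_n)\;,\qquad\sA_{n,k}=\sA_{n-1}\cdots\sA_k\;.
\]
As long as Proposition~\ref{prop:apriori} applies,
\begin{equation}\label{expand}
W_{n+1}=\sA_nW_n+S_n^\circ+O(g^\infty)\;,\qquad S_n=\sB_n(W_n,W_n)+\sC_n(W_n,W_n,W_n)+O(g^2)\;.
\end{equation}
The form $\dd{\cdot,\cdot}$ is invariant under $\cS$. It vanishes on $(\sA_n-\cS)X$, because the kernel $\kappa$ in the proof of Lemma~\ref{lem:av} has integral zero. We can therefore pair forces of different levels, by transporting them to a common level with either $\cS$ or the $\sA_n$.

\subsection{Size of the increments}

The obvious bound on $\Sigma_{n+1}-\Sigma_n$ is $g^{3/2}$, which is too large to be summed over $N\asymp\hat g/g$ levels. The next lemma provides the missing factor $\sqrt g$.

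\begin{lemma}\label{lem:orth}
Let $n\ge m$, and suppose that $\|\bar F_k\|\le\eta$ and $|\Sigma_k|\le2g$ for $k\le n$. Then
\[
|\dd{W_k,S_n}|\le Cg^2L^{-c(n-k)}+g^{7/3}\;,\qquad n-m\le k\le n\;.
\]
\end{lemma}

\begin{proof}
\emph{First step: linear transport.} For a centred $X$ of level $k$, we have
\[
\sA_{n,k}X=\cS^{n-k}X+\sum_{j=k}^{n-1}\cS^{n-j-1}(\sA_j-\cS)\sA_{j,k}X\;.
\]
Since $\eta$ is small, \eqref{av1}, \eqref{av2} and induction give $\tn{\sA_{n,k}X}\le C\tn X$. The same induction shows that
\begin{equation}\label{irr}
\tn{\cS^iX}\le aL^{-i}\ \text{ for all }i\qquad\Longrightarrow\qquad\tn{\sA_{n,k}X}\le CaL^{-(n-k)/2}\;.
\end{equation}
For $k\le j\le n$, the force $\sA_{j,k}X-\cS^{j-k}X[0]$ satisfies the hypothesis of \eqref{irr}, again by \eqref{av1} and \eqref{av2}. Hence
\begin{equation}\label{forget}
\sA_{n,k}X=\sA_{n,j}\cS^{j-k}X[0]+O\big(L^{-(n-j)/2}\tn X\big)\;.
\end{equation}

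\medskip\noindent\emph{Second step: cumulants.}
Consider $a\in\{3,4\}$ stationary functions of the form $\cS^iX_l[0]$, with $i\ge1$ and $X_l=O(1)$. By Lemma~\ref{lem:sum}(b) and scaling, their joint cumulant, integrated over one of the points, is $O(L^{-\omega(a-2)i})$ uniformly in the other points.

Consider also a multilinear form in such functions of level $j$, composed of the maps $\sA,\sB,\sC$ of levels $j,\dots,n$ and evaluated at $\phi=0$. If we absorb the last filter $\chi$ of each argument into the form, then by Lemma~\ref{lem:R} it is given by a kernel of $L^1$ norm at most $C^{n-j+1}$. Now let $X_1,X_2,X_3=O(1)$ be stationary and centred, of level $k$. Use \eqref{forget} with $n-j$ equal to a small fixed fraction of $n-k$. The two observations above yield
\begin{equation}\label{third}
\big|\dd{X_1,\sB_n(\sA_{n,k}X_2,\sA_{n,k}X_3)}\big|\le CL^{-c(n-k)}\;.
\end{equation}

\medskip\noindent\emph{Third step: expansion.}
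For $n-m\le j\le n$, put $V_j=\sA_{j,n-m}W_{n-m}$ and $U_j=\sB_j(V_j,V_j)^\circ$. By \eqref{expand},
\begin{align*}
W_k&=V_k+\sum_{j<k}\sA_{k,j+1}U_j+O(m^2g^{3/2})\;,\\
S_n&=\sB_n(V_n,V_n)+2\sum_{j<n}\sB_n(V_n,\sA_{n,j+1}U_j)+\sC_n(V_n,V_n,V_n)+O(m^2g^2)\;.
\end{align*}
By \eqref{third}, $\dd{U_j,S_n}=O(g^2L^{-c(n-j)}+mg^{5/2})$. It remains to prove that $\dd{W_{n-m},S_n}=O(m^2g^{5/2})$.

By \eqref{third} again, the first term of $S_n$ and the terms with $j<n-\sqrt m$ contribute $O(g^\infty)$. In the other terms we use \eqref{forget} to replace each $V_j$ by $\sA_{j,j_0}w$, where
\[
j_0=n-\lceil2\sqrt m\rceil\;,\qquad w=\cS^{j_0-n+m}W_{n-m}[0]\;.
\]
The error is $O(g^\infty)$. We are left with the covariance of $\int w$ with trilinear and linear forms in $w$, whose kernels have norm at most $C^{\sqrt m}$. The fourth cumulant of $w$ is $O(L^{-m})$ and can be neglected, so Wick's formula applies. In each pairing, the argument paired with $\int w$ is replaced by a \emph{constant} force. By the last assertion of Lemma~\ref{lem:R}, the $\sA_j$ map constants to constants, and $\sB_j,\sC_j$ vanish as soon as one argument is constant. All pairings therefore vanish.
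\end{proof}

\begin{proposition}\label{prop:global}
If $g_0$ is small, then for all $n\le N$ one has $\|\bar F_n\|\le\eta$, $|\cF_n|\le2\eta^2$ and $|\Sigma_n|\le2g$. The $M_n$ can be chosen so that $M'_n=M_n$ for $1\le n\le N$ and $|M_n|\le Cg$ for all $n$.
\end{proposition}

\begin{proof}
Assume the three bounds up to level $n$. Then $\E H_n=\cR\bar F_n+O(g)$. By Lemmas~\ref{lem:R} and~\ref{lem:loc},
\begin{equation}\label{inc1}
|\cF_{n+1}-\cF_n|+|M'_{n+1}-L^2M_n|\le Cg\;,
\end{equation}
and $\|\bar F_{n+1}\|\le C_0\eta^2+(C_0L^{-1}+C\eta)\eta+C\sqrt g\le\eta$. By \eqref{expand},
\begin{equation}\label{inc2}
\Sigma_{n+1}-\Sigma_n=2\dd{W_n,S_n}+\dd{S_n,S_n}+O(g^\infty)\;.
\end{equation}
This is always $O(g^{3/2})$, and it is $O(g^2)$ for $n\ge m$ by Lemma~\ref{lem:orth}. As $Ng\le\hat g$, summation gives $|\cF_{n+1}-\cF|\le C\hat g$ and $|\Sigma_{n+1}/g-\mathrm{Id}|\le C\hat g+o(1)$. This closes the induction.

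If $d=2$, then $M'_n=0$ by symmetry. Let $d=4$, and put $r_n=M'_{n+1}-L^2M_n=O(g)$. This is a continuous function of $(M_0,\dots,M_N)$. Consider the map that replaces $M_N$ by $0$, and $M_n$ by $L^{-2}(M_{n+1}-r_n)$ for $n<N$. It preserves the set $\{\max|M_n|\le\sqrt g\}$, so it has a fixed point by Brouwer's theorem. This fixed point has the required properties.
\end{proof}

We fix this choice, and define the counterterm by $M_\eps=\eps^{-2}M_0$.

\subsection{Identification of the flow}

\begin{proposition}\label{prop:ode}
As $\eps\to0$, $(\cF_n,\Sigma_n/g)\to(\cF_*,\Sigma_*)$ uniformly over $N-m\le n\le N$.
\end{proposition}

\begin{proof}
Fix an integer $J$ and put $R=L^J$. We show that, for $\eps$ small enough and $m\le k\le N-m$,
\begin{equation}\label{euler}
\begin{aligned}
\cF_{k+J}-\cF_k&=g\,\big(\beta(\cF_k,\Sigma_k/g)\log R+O(1)\big)\;,\\
\Sigma_{k+J}-\Sigma_k&=g^2\big(\gamma(\cF_k,\Sigma_k/g)\log R+O(\sqrt J)\big)\;,
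\end{aligned}
\end{equation}
with constants independent of $J$. This is an Euler scheme for \eqref{flow} with step $g\log R$, whose error per unit time is $O(J^{-1/2})$. The total time $gN\log L$ tends to $\hat g$, and the first and last $m+J$ levels are negligible by \eqref{inc1} and \eqref{inc2}. The proposition then follows from Gronwall's lemma, by letting $\eps\to0$ and then $J\to\infty$.

\medskip\noindent\emph{First step: reduction to a model.}
Define
\[
\hat F_0[\phi]=\chi*\cF_k(\chi*\phi)\;,\qquad\hat F_j=\cR^j\hat F_0\;,\qquad w=\cS^mW_{k-m}[0]\;.
\]
Let $\hat\sA_j,\hat\sB_j$ be the analogues of $\sA,\sB$ at $\hat F_j$, and put $\hat V_j=\hat\sA_{j,0}w$. As in the proof of Proposition~\ref{prop:global}, $\|\hat F_j\|\le\eta$. For $j\le J$, the local parts of $\bar F_{k+j}$ and $\hat F_j$ differ by $o(1)$. Lemmas~\ref{lem:R} and~\ref{lem:loc} therefore give, by induction,
\[
\|\bar F_{k+j}-\hat F_j\|\le L^{-j/2}+o(1)\;.
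\]
By \eqref{expand} and \eqref{forget}, $W_{k+j}=\sA_{k+j,k}w+O(L^{-j/2}\sqrt g+mg)$. We replace the factors $\sA_{k+i}$ by $\hat\sA_i$ one at a time, using \eqref{av2} and \eqref{irr}. For $\eps$ small in terms of $J$, we obtain
\[
W_{k+j}=\hat V_j+O(L^{-j/3}\sqrt g)\;,\qquad S_{k+j}=\hat\sB_j(\hat V_j,\hat V_j)+O(L^{-j/3}g)\;.
\]
By the chain rule,
\[
\Theta_J:=\tfrac12D^2\cR^J(\hat F_0)(w,w)=\sum_{j<J}\hat\sA_{J,j+1}\hat\sB_j(\hat V_j,\hat V_j)\;.
\]
The maps $\hat\sA_j$ preserve $\dd{\cdot,\cdot}$, and they preserve $\Loc_\omega$ by Lemma~\ref{lem:loc}. Summing over $j$, and using Lemma~\ref{lem:orth} for the cross terms with $W_k$, we get
\begin{equation}\label{reduce}
\begin{aligned}
\cF_{k+J}-\cF_k&=\Loc_\omega\E\Theta_J+O(g)\;,\\
\Sigma_{k+J}-\Sigma_k&=\dd{\Theta_J,\Theta_J}+O\big(g^2+g\,|\dd{\Theta_J,\Theta_J}|^{1/2}\big)\;.
\end{aligned}
\end{equation}

\medskip\noindent\emph{Second step: computation in the model.}
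By Lemma~\ref{lem:sum}(b) and \eqref{inc2}, the spectral density of $w$ is $|\hat P^{(m)}|^2(\Sigma_k+o(g))$, and its fourth cumulant is negligible. The torus has side at least $L^m$, so sums over momenta can be replaced by integrals. For fixed $J$, these approximations cause errors $o(g)$ and $o(g^2)$ in the two lines of \eqref{reduce}.

Recall that $\cR^J$ is a single step with kernel $\Gamma_J=K*(\delta-P^{(J)}_R*P^{(J)}_R)$. In the units of level $k$, and up to filters which preserve polynomials, $\Theta_J$ is the term of second order in $w$ of the solution of
\[
v=\chi*\cF_k(\phi+\chi*\Gamma_J*v)+w\;.
\]
The local part is computed on backgrounds $\phi_{(s)}$, up to errors $O(s^{\omega+1})$. To this precision, $\Gamma_J$ annihilates the term of order zero of $v$, and also the expectation of its term of order two. A term in which $\Gamma_J$ acts on the second order part of $v$ does not contribute to $\dd{\cdot,\cdot}$ either. In \eqref{reduce}, we may thus replace $\Theta_J$ by
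\[
\tfrac12D^2\cF_k(\phi)(X,X)\;,\qquad\text{where}\quad X=\chi*\Gamma_J*\big(\chi*(D\cF_k(\phi)X)+w\big)\;.
\]
This is \eqref{linearised} with smooth cutoffs inserted.

Each coefficient in \eqref{reduce} is now an integral over one space-time momentum $q$. On $\{1/R<|q|<1\}$ the cutoffs equal $1+O(|q|+(R|q|)^{-1})$, with the corresponding bounds on their derivatives. After division by $g$, respectively $g^2$, the integrand therefore differs there from the homogeneous integrand of \eqref{betagamma} by $O\big((|q|+(R|q|)^{-1})|q|^{-2\omega}\big)$. The rest of the integral is $O(1)$, because $\hat\chi$ decays rapidly and $1-(\hat P^{(J)})^2$ vanishes to high order at the origin. This proves \eqref{euler}.
\end{proof}

\section{Solution map and convergence}\label{sec:final}

Fix $T>0$. Let $\Omega_\eps$ be the event that there is no large point at any level $n\le N$ during the time interval $[0,T]$ of the original units. By Propositions~\ref{prop:apriori} and~\ref{prop:global}, its complement has probability at most $C_T\Lambda^d\eps^{-2\omega}e^{-\eta^2/Cg}$. This tends to zero if $g_0$ is small. We work on $\Omega_\eps$ and up to time $T$. By causality and \eqref{rec}, the restricted forces $F_n=\bar F_n+W_n^+$ then satisfy
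\[
F_{n+1}=\cR F_n-c_n\;,\qquad c_n=\E H_n^+[0]\;.
\]
The function $c_n$ depends on $t$ only, and it vanishes by symmetry if $d=4$. If $d=2$, such functions are annihilated by $K$ and $\Gamma$, and identities between $E'$-valued functions are understood modulo them.

Let $(\phi,v)$ vanish at negative times and satisfy $\phi=K*(v+f)$. Write $\phi_n,v_n,f_n$ for the convolutions of $\phi,v,f$ with $\chi_{\ell_1}*\dots*\chi_{\ell_n}$, expressed in the units of level $n$. By the definition of $\Gamma$,
\begin{equation}\label{levels}
\phi_n=K*(v_n+f_n)=\phi_{n+1}^L+\Gamma*v_n+\Gamma*f_n\;,\qquad\|\Gamma*f_n\|\le C_f\ell_n^{20}\;.
\end{equation}

\begin{lemma}\label{lem:closure}
Let $n_*=N$ if $f=0$, and otherwise let $\ell_{n_*}$ be small enough in terms of $f$. For $n\le n_*$ there are restricted forces $F_n^f$ such that $F_0^f=F_0$, $\|F_n^f-F_n\|_\infty\le C_f\ell_n^{20}$, and $F^f_n=F_n$ if $f=0$. They have the following property. If $|\phi_n|$ and $|\phi_{n+1}|$ are at most $\frac12$ up to some time, then up to that time
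\[
\sup\big|v_{n+1}-F_{n+1}^f[\phi_{n+1}]\big|\le C_0L^\omega\sup\big|v_n-F_n^f[\phi_n]\big|\;.
\]
\end{lemma}

\begin{proof}
Set $F_{n+1}^f=\cR\big(F_n^f[\,\cdot+\Gamma*f_n]\big)-c_n$. Lemma~\ref{lem:R} only uses the values of a force on the ball of radius $\frac34$. On this ball, the shift changes $F_n^f$ by $O(\ell_n^{20})$, by Cauchy's formula. Since $\cR$ has Lipschitz constant $C_0L^\omega<L^{20}/2$, the bound on $F_n^f-F_n$ follows by induction. By \eqref{levels}, $v_n$ solves the fixed point problem \eqref{defR} for the shifted force and the field $\phi_{n+1}$, up to the error $v_n-F_n^f[\phi_n]$. This problem is a contraction, whence the last estimate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Equation \eqref{E} has a local classical solution $\phi=\phi_\eps$, which can be continued as long as it remains bounded. Take $v=\cF(\phi)+M_\eps\phi+\sqrt g\,\one_{t>0}\xi_\eps$, so that $v_0=F_0[\phi_0]$. Let $T_*\le T$ be the largest time up to which $|\phi_n|\le\frac12$ for all $n\le n_*$. By Lemma~\ref{lem:closure}, up to time $T_*$ we have the closed equations
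\begin{equation}\label{closed}
\phi_n=K*\big(F_n^f[\phi_n]+f_n\big)=\phi_{n+1}^L+\Gamma*F_n^f[\phi_n]+\Gamma*f_n\;.
\end{equation}
For $n<n_*$, the second expression gives $|\phi_n|\le C_0/L+C\eta+C_f\ell_n^{20}\le\frac14$. To prove that $T_*=T$, it is thus enough to show that $|\phi_{n_*}|\le\frac14$ up to time $T_*$. We shall also use that
\begin{equation}\label{small}
\sup_z\|W^+_{N-j,z}\|\to0\quad\text{in probability, for each fixed }j\;,
\end{equation}
where the supremum is over times up to $T$. This follows from \eqref{apriori}, since $g\log\Lambda\to0$.

\medskip\noindent\emph{First step: existence and tightness in (i).}
Let $f=0$. We have
\begin{equation}\label{lip}
|F_n[\phi_n](z)|\le\|W^+_{n,z}\|+2\eta\sup_{z':\,t'\le t}e^{-|z'-z|}|\phi_n|(z')\;.
\end{equation}
Gronwall's lemma, applied to the first expression in \eqref{closed}, gives $\sup|\phi_N|\le C_T\sup\|W^+_{N,z}\|$. By \eqref{small}, the event $\Omega'_\eps=\Omega_\eps\cap\{T_*=T\}$ has probability tending to one. We set $\phi=0$ outside this event.

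Let $a_n$ be the supremum over unit balls of the $L^4$ norm of the maximum of $|\phi_n|$ on the ball. The same Gronwall argument for local maxima, together with \eqref{apriori}, gives $a_N\le C_T\sqrt g$. The second expression in \eqref{closed} and \eqref{lip} give $a_n\le C_0L^{-1}a_{n+1}+C\sqrt g+C\eta a_n$. Hence $a_n\le C_T\sqrt g$ for all $n$.

In the original units, the $n$th filtered field is thus of size $\sqrt g/\ell_n$. Applying the next filter changes a test function $\psi$ by at most $C\ell_n^2\|\psi\|_{W^{2,1}}$ in $L^1$. Summing over $n$, we obtain
\begin{equation}\label{tight}
\|\langle\phi,\psi\rangle\|_4\le C_T\sqrt g\,\|\psi\|_{W^{2,1}}
\end{equation}
for $\psi$ supported in $\{t<T\}$. Moreover, replacing $\phi$ by its $n$th filtered version changes $\langle\phi,\psi\rangle$ by $O(\ell_n\sqrt g)$. In particular, $g^{-1/2}\phi$ is tight as a distribution.

\medskip\noindent\emph{Second step: the limit in (i).}
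Take $n=N-j$, where $j\to\infty$ slowly enough that $\sqrt g\,\ell_n^{-\omega}\to0$. By the first step,
\[
F_n[\phi_n]=W_n^+[0]+D\bar F_n(0)\phi_n+O(g)\quad\text{in }L^2\;.
\]
Insert this into \eqref{closed}, apply $\partial_t-\Delta$, return to the original units, divide by $\sqrt g$, and test against a fixed smooth function. The remainder tends to zero.

The map $D\bar F_n(0)$ is a convolution, which we move onto the test function. By the Taylor expansion in Lemma~\ref{lem:loc}, it acts there as the adjoint of the linear part of $\cF_n$, up to an error $O(\ell_n+g\ell_n^{-2})$ in $W^{2,1}$. This error is negligible by \eqref{tight}, and $\cF_n\to\cF_*$ by Proposition~\ref{prop:ode}.

As in the third step of the proof of Proposition~\ref{prop:apriori}, we may replace $W_n^+[0]$ by $\one_{t>0}W_n[0]$. The stationary field $g^{-1/2}W_n[0]$ is bounded in $\tn\cdot_{\psi_2}$, its integrated covariance tends to $\Sigma_*$, and it is tested at the diverging scale $1/\ell_n$. By the proof of Lemma~\ref{lem:sum}(a), it is approximated uniformly in $\eps$ by fields with finite range of dependence. The central limit theorem for such fields shows that it converges in law to $\Sigma_*^{1/2}\xi$.

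Every limit point of $g^{-1/2}\phi$ therefore solves \eqref{lin} in the sense of distributions. It vanishes at negative times and inherits the bound \eqref{tight}. Since $\cF_*^{(1)}$ is small, \eqref{lin} is parabolic. Testing against solutions of the backward equation shows that there is only one such solution. This proves (i).

\medskip\noindent\emph{Third step: proof of (ii).}
The pair $(\Phi,V)$ with $V=\cF_*(\Phi)$ also satisfies \eqref{levels}. Take $n_*=N-j_*$, with $j_*$ fixed and so large that Lemma~\ref{lem:closure} applies and $|\Phi_n|\le\frac18$ for all $n\le n_*$. Let $n=n_*-j$ with $j$ fixed. By \eqref{loc}, Proposition~\ref{prop:ode} and \eqref{small},
\[
\sup\big|V_n-F_n^f[\Phi_n]\big|\le C_\Phi\ell_n^{\omega+1}+o(1)
\]
in probability. Applying Lemma~\ref{lem:closure} $j$ times, we find that the same quantity at level $n_*$ is at most $C_\Phi(C_0/L)^j+o(1)$. Since $j$ is arbitrary, it tends to zero in probability.

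Thus $\phi_{n_*}$ and $\Phi_{n_*}$ solve the first equation in \eqref{closed}, the latter up to an error that vanishes uniformly. By Gronwall's lemma, $\sup|\phi_{n_*}-\Phi_{n_*}|\to0$ in probability up to time $T_*$. Hence $T_*=T$ with probability tending to one. Finally, the bounds $|\phi_n|\le\frac12$ for $n\le n_*$ show, as in the first step, that filtering $\phi$ at level $n_*$ changes $\langle\phi,\psi\rangle$ by $O(\ell_{n_*})$. The same holds for $\Phi$. As $j_*$ can be taken arbitrarily large, $\phi_\eps$ converges to $\Phi$.
\end{proof}

\end{document}
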